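\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{hyp}{Hypothesis (S)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\op}[1]{\operatorname{#1}}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth discriminants and roots of congruences]{Smooth discriminants and the roots of congruences to prime moduli}
\author{Claude}
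\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a Galois number field of any degree, and let $\theta\in K$ be irrational. We show that the residues of $\theta$ modulo the primes that split in $K$ are equidistributed, provided that a positive proportion of the integers of $K$ have smooth discriminant, with some uniformity in boxes and progressions. This hypothesis asks for neither cancellation nor an asymptotic formula. The proof samples Weyl sums along random lines and obtains bilinear estimates from the multidimensional Szemer\'edi theorem. We verify the hypothesis for cyclic cubic fields. In higher degree our result is conditional.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $f\in\Z[t]$ be irreducible of degree at least $2$. It is conjectured that the fractions $\nu/p$, with $p$ prime and $f(\nu)\equiv0\pmod p$, are equidistributed in $\mathbb R/\Z$. Hooley \cite{Ho64} proved the analogous statement in which the modulus runs over all integers; see Kowalski and Soundararajan \cite{KS} for a generalization. For quadratic $f$, the conjecture is a theorem of Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{To}. In higher degree one meets exponential sums that are very short compared with their modulus. Hooley \cite{Ho78} studied $t^3-2$ under his Hypothesis $R^*$, which postulates cancellation in such sums. Heath-Brown \cite{HB1} avoided $R^*$ in his work on large prime factors of $t^3+2$ by restricting to moduli that factorize well.

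In this article we reduce the conjecture, for every $f$ that defines a Galois field, to a lower bound for the number of smooth values of one form. Let $K/\Q$ be Galois of degree $n\geq2$, with group $G$, ring of integers $\cO$ and norm $N$. Identify $\cO$ with $\Z^n$ by a basis whose first element is $1$, and let $|\cdot|$ be the sup norm. A \emph{cube} of modulus $q$ and side $L$ is a set $v+q\{0,\dots,L-1\}^n\subset\cO$. An integer is \emph{$y$-smooth} if it is non-zero and has no prime factor above $y$. For $\alpha\in K$ put
\[D(\alpha):=\prod_{\sigma\neq\tau}(\alpha^\sigma-\alpha^\tau),\]
the product being over ordered pairs in $G$. Up to sign, this is the discriminant of $\alpha$.

\begin{hyp}
For every $\eta>0$ there is $c>0$ with the following property. If $L$ is large and $q,\ |v|/L\leq\exp(\sqrt{\log L})$, then $D(\alpha)$ is $L^\eta$-smooth for at least $cL^n$ elements $\alpha\in v+q\{0,\dots,L-1\}^n$.
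\end{hyp}

This is what the usual heuristic for smooth values of polynomials predicts; compare Martin \cite{Ma}. Write $e(y):=\exp(2\pi iy)$. If $\p$ has prime norm $p$ and $\theta\in K$ is integral at $\p$, let $\theta_\p\in\Z/p\Z$ be its residue.

\begin{theorem}\label{main}
Assume that $K$ satisfies {\rm(S)}. There is a constant $C_K$ such that, for every $\theta\in K\setminus\Q$,
\[\sum_{N\p=p\leq x}e(\theta_\p/p)\ll_\theta\frac{x(\log\log x)^{C_K}}{(\log x)^2}.\]
\end{theorem}

By Weyl's criterion, the points $((\theta_1)_\p/p,\dots,(\theta_s)_\p/p)$ are then equidistributed in $(\mathbb R/\Z)^s$ whenever $1,\theta_1,\dots,\theta_s\in K$ are linearly independent over $\Q$. In particular, if $K$ is the splitting field of $f$, the roots of $f$ are equidistributed modulo the completely split primes. If one root of $f$ generates $K$, this is the full conjecture for $f$.

\begin{theorem}\label{cubic}
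Cyclic cubic fields satisfy {\rm(S)}.
\end{theorem}

We do not prove (S) in degree $4$ or more, so we do not settle the conjecture in those degrees. Theorem \ref{cubic} concerns smooth values of a binary cubic form. Such values were studied by Balog, Blomer, Dartyge and Tenenbaum \cite{BBDT} and by Lachand \cite{La}. We give a direct proof because we need uniformity in the cube.

\subsection{Methodology}
A sieve reduces Theorem \ref{main} to linear and bilinear sums of a phase function $\Phi$ on $\cO$. Along a line, $\Phi$ is essentially periodic, with period governed by a resultant $\Delta$. If $\Delta$ is smooth, the $q$-analogue of van der Corput's method gives cancellation, as in \cite{GR,HB1}. At best a small positive proportion of lines have this property, and the others cannot be discarded.

We therefore argue by contradiction. If a sum is large, a density increment in the style of S\'ark\"ozy \cite{Sa} finds a box in which almost every line inherits the bias. A positive proportion of lines with cancellation is then impossible. For linear sums, (S) supplies these lines. For bilinear sums, $\Delta$ has $n-1$ further factors, which involve both variables. We choose the directions of the lines so that these factors are norms of translates of the larger variable. The theorem of Furstenberg and Katznelson \cite{FK} then makes them smooth simultaneously, with no further hypothesis.

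\subsection{Organization}
There are four sections after this one. Section \ref{s2} studies $\Phi$ along lines. Section \ref{s3} bounds the variance of averages along random lines. In Section \ref{s4} we construct a weight supported on elements of smooth norm and prove Theorem \ref{cubic}. In Section \ref{s5} we prove the linear and bilinear estimates and deduce Theorem \ref{main}.

\section{Roots of congruences along lines}\label{s2}
This section introduces the phase function and establishes cancellation on suitable lines. Throughout, $\E$ denotes an average. Implied constants may depend on $K$, $\theta$ and any fixed exponents.

We use the following standard fact. Let an integer polynomial of degree at most $d$ in $s$ variables be non-zero modulo $p$. Then the proportion of its zeros modulo $p^j$ is
\begin{equation}\label{zeros}
\leq d/p\qquad\text{and}\qquad\ll_{d,s}p^{-j/ds}.
\end{equation}
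For $s=1$ the second bound follows by factoring over $\overline{\Q}_p$, and in general by induction on $s$.

\subsection{Local phases}
Fix $\theta\in K\setminus\Q$ and $\sigma_0\in G$ with $\theta^{\sigma_0}\neq\theta$. Fix integral representatives of the ideal classes. Let $S$ be a finite set of rational primes containing the ramified primes and those dividing the norms of these representatives. Enlarge $S$ so that $\theta$ is integral, and $\theta^{\sigma_0}-\theta$ is a unit, outside $S$.

If an ideal $\m$ is prime to $S$ and $\Z\to\cO/\m$ is onto, put $\varphi(\m):=e(r/N\m)$, where $r\in\Z$ and $r\equiv\theta\pmod\m$. Otherwise put $\varphi(\m):=0$.

Let $e_p$ be the character of $\Q_p/\Z_p$ that agrees with $e$ on $\Z[1/p]$. Then $\prod_pe_p=e$ on $\Q$. Let $\vartheta=c\theta$, where $c$ is a fixed non-zero integer composed of primes of $S$. Write $\cO_p=\cO\otimes\Z_p$. For $0\neq\alpha\in\cO$ and $p\notin S$, define
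\[\Phi_p(\alpha):=e_p(r/N\alpha),\qquad r\in\Z_p,\quad r\equiv\vartheta\pmod{\alpha\cO_p},\]
if $\Z_p\to\cO_p/\alpha$ is onto, and $\Phi_p(\alpha):=0$ if not. Put $\Phi_p:=1$ for $p\in S$, and set $\Phi:=\prod_p\Phi_p$ and $\Phi(0):=0$. If $(\alpha)=\mathfrak c\m$, where $\m$ is prime to $S$ and $N\alpha=cN\m$, then
\begin{equation}\label{ideal}
\varphi(\m)=\Phi(\alpha).
\end{equation}

\subsection{Cancellation on good lines}
Let $k\in\{1,2\}$ and
\[\alpha(t)=\prod_{i=1}^k(\beta_i+t\gamma_i),\qquad\beta_i,\gamma_i\in\cO,\quad\gamma_i\neq0.\]
Put $m(t):=N\alpha(t)$, $R:=\op{Res}(\alpha,m/\alpha)$ and $\Delta:=NR$. The \emph{determinants} of $\alpha$ are the numbers
\begin{equation}\label{det}
\beta_i^\sigma\gamma_j^\tau-\beta_j^\tau\gamma_i^\sigma\qquad(\sigma\neq\tau),
\end{equation}
one, up to sign, for each unordered pair $\{(i,\sigma),(j,\tau)\}$. Up to sign, $\Delta$ is the square of their product, and each $R^\sigma$ is a product of some of them without repetition. The content of $m$ divides $\Delta$.

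Suppose that $\Delta\neq0$. Choose $U\in\cO[t]$ of degree less than $k$ with $Um/\alpha\equiv R$ modulo $\alpha\cO[t]$, and put
\begin{equation}\label{r}
r(t):=\op{Tr}\Big(\frac{\vartheta\,U(t)\,m(t)}{R\,\alpha(t)}\Big)\in\Q[t].
\end{equation}
This is the unique polynomial of degree less than $kn$ that is congruent to $\vartheta^\sigma$ modulo $\alpha^\sigma$ for every $\sigma$.

\begin{definition}\label{good}
Fix $\eta'>0$ and let $X$ be large. We call $\alpha$ \emph{good, with special prime $q$}, if:
\begin{enumerate}
\item $0<|\Delta|\leq X^{O(1)}$, and every prime power dividing $\Delta$ is at most $X^{1/100}$;
\item $|r(t)|\leq X^{1/10}$ for $0\leq t\leq X^{1/2}$;
\item $q\geq X^{\eta'}$, $q$ divides $N\op{Res}(\alpha,\alpha^{\sigma_0})$, $q^3\nmid\Delta$, and $q\nmid N\gamma_i$ for each $i$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{line}
Let $\alpha_1,\dots,\alpha_s$ be good, with $s\leq4$. Suppose that the special prime $q$ of $\alpha_1$ does not divide $\Delta(\alpha_j)$ for $j>1$. Then for every $A>0$,
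\[\E_{0\leq t<X^{1/2}}\prod_{j=1}^s\Phi(\alpha_j(t))\ll(\log X)^{-A}.\]
The same holds if some of the factors are replaced by their complex conjugates.
\end{proposition}

\begin{proof}
Consider one good $\alpha$. If $p\notin S$ and $p\nmid\Delta$, then $r\equiv\vartheta$ modulo $\alpha\cO_p[t]$. The same construction applies with any element of $\cO$ in place of $\vartheta$, so $\Z_p\to\cO_p/\alpha(t)$ is onto. Hence $\Phi_p(\alpha(t))=e_p(r(t)/m(t))$ when $m(t)\neq0$. The product formula gives
\[\Phi(\alpha(t))=e\Big(\frac{r(t)}{m(t)}\Big)\prod_{p\mid\Delta\text{ or }p\in S}H_p(t),\qquad H_p(t):=\Phi_p(\alpha(t))\,e_p\Big(-\frac{r(t)}{m(t)}\Big).\]
Only $O(X^{1/5})$ integers $t$ have $|m(t)|\leq X^{1/5}$. For the other $t$ in our range, the first factor is $1+O(X^{-1/10})$.

Suppose that $v_p(m(t))\leq j$. Then $p^j\in\alpha(t)\cO_p$, so this ideal depends only on $t$ modulo $p^{j+1}$. It follows that $H_p(t)1_{v_p(m(t))\leq j}$ has period $p^{2j+v_p(\Delta)+1}$, times a bounded power of $p$ if $p\in S$.

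Let $Z=(\log X)^{A+1}$, and let $p^{c_p}$ exactly divide the content of $m$. Take $j=c_p$ if $p>Z$, and $j=c_p+\lfloor2n\log Z/\log p\rfloor$ if $p\leq Z$. By \eqref{zeros}, this truncation alters $H_p$ for a proportion $O(1/Z)$ of the $t$. There are $O(\log X/\log\log X)$ primes, so the total error is acceptable. Each period is $\ll p^{4v_p(\Delta)}Z^{4n}$, hence at most $X^{1/20}$. The product of all the periods is $X^{O_A(1)}$.

Grouping the factors, we are left to bound $\E_t\,f_0(t)f_1(t)\cdots f_J(t)$. Here $J=O_A(1)$, and for $j\geq1$ the function $f_j$ is bounded by $1$ and has a period $q_j\leq X^{1/10}$ prime to $q$. The function $f_0$ is the truncated factor $H_q$ of $\alpha_1$.

Take $\alpha=\alpha_1$. Since $q^3\nmid\Delta$, each $R^\sigma$ has valuation at most $1$ at every $\q\mid q$. So $\bar r:=qr$ is $q$-integral. The polynomial $r$ itself is not. Otherwise, evaluating it at a common root of $\alpha$ and $\alpha^{\sigma_0}$ modulo some $\q\mid q$ would give $\vartheta\equiv\vartheta^{\sigma_0}\pmod\q$. Thus, modulo $q$, the rational function $\bar r/m$ is non-zero and vanishes at infinity. It therefore has a finite pole. When $q\nmid m(t)$, we have $f_0(t)=e(-\bar r(t)m(t)^{-1}/q)$, with the numerator computed modulo $q$.

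Apply van der Corput's inequality $J$ times, with shifts $hq_j$ for $0\leq h<q$. The $j$-th step removes $f_j$. Writing $\partial_hf(t)=f(t+h)\overline{f(t)}$, we get
\[\big|\E_t\,f_0\cdots f_J\big|^{2^J}\ll\E_{h_1,\dots,h_J\bmod q}\big|\E_{t\bmod q}\,\partial_{h_1}\cdots\partial_{h_J}f_0(t)\big|+X^{-1/3}.\]
A non-empty set of fewer than $q$ points of $\overline{\mathbb F}_q$ is not invariant under a non-zero translation. So if all $h_j\neq0$, the differenced phase still has a finite pole. Its degree is bounded, and Weil's bound for rational phases (see \cite{Bo}) makes the inner average $O(q^{-1/2})$. This is a power saving in $X$.
\end{proof}

\section{Averages along random lines}\label{s3}
Here we show that averages along random lines are controlled by averages over cubes of small modulus. Let $Y,T,B$ be positive integers. Choose $\delta\in[1,Y]^n\subset\cO$ and $b\in[1,B]$ uniformly and independently, and put
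\[\bd:=\delta\quad(k=1),\qquad\qquad\bd:=(\delta,\ bN(\delta)\delta)\quad(k=2).\]
For finitely supported $g:\cO^k\to\mathbb C$, let $A_\bd g(z):=\E_{0\leq t<T}\,g(z+t\bd)$. We write $\|g\|_2^2=\sum|g(z)|^2$.

Let $\rho(q)$ be the largest proportion of zeros modulo $q$ of an integer polynomial in $n+1$ variables, of degree at most $n+2$ and content prime to $q$. This function is multiplicative. By \eqref{zeros}, there is $C_0=C_0(n)$ with
\begin{equation}\label{rho}
\sum_{q\leq Y}\rho(q)\leq\prod_{p\leq Y}\big(1+O(1/p)\big)\ll(\log Y)^{C_0}.
\end{equation}

\begin{proposition}\label{variance}
There is $C_1=C_1(K)\geq1$ with the following property. Let $Y$ be large, let $T,B\geq Y^{2C_1}$, and put $T':=\lfloor T/Y^{C_1}\rfloor$. Let $M_qg(z)$ be the mean of $g$ on
\[z+q\big([0,T')^n\times[0,T'B)^n\big),\]
the second factor being omitted if $k=1$. Then
\[\E_\bd\|A_\bd g\|_2^2\ll Y^{-1/C_1}\|g\|_2^2+\sum_{q\leq Y}\rho(q)\|M_qg\|_2^2.\]
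\end{proposition}

\begin{proof}
We treat $k=2$. For $k=1$, delete $b$ and $\xi_2$ below. Put $\epsilon=Y^{-1/C_1}$ and $\Omega(\xi)=\E_\bd|\E_te(t\,\xi\cdot\bd)|^2$. By Parseval, it suffices to prove the following for each $\xi=(\xi_1,\xi_2)$ with $\Omega(\xi)\geq2\epsilon$. There is $q\leq Y$ such that $\Omega(\xi)\ll\rho(q)$ and the Fourier multiplier of $M_q$ at $\xi$ has absolute value at least $1/2$. The exponents $O(1)$ below do not depend on $C_1$, and $\|\cdot\|$ is the distance to the nearest integer.

We have $\|\xi\cdot\bd\|\leq1/(\epsilon T)$ with probability at least $\epsilon$. Call $\delta$ \emph{popular} if this holds for at least $\epsilon B/2$ values of $b$. A proportion at least $\epsilon/2$ of the $\delta$ are popular.

We recall Vinogradov's lemma \cite[Lemma 3.2]{GT}. Let $0<\epsilon'<1/2$ and $\ell\leq\epsilon'/2$. If $by$ lies in an arc of $\mathbb R/\Z$ of length $\ell$ for at least $\epsilon'B$ integers $b\in[1,B]$, then $\|hy\|\ll\ell\epsilon'^{-O(1)}/B$ for some $1\leq h\ll\epsilon'^{-O(1)}$. So each popular $\delta$ has an $h\leq\epsilon^{-O(1)}$ with
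\[\|hN(\delta)\,\xi_2\cdot\delta\|\leq\frac{\epsilon^{-O(1)}}{TB},\qquad\text{and hence}\qquad\|h\,\xi_1\cdot\delta\|\leq\frac{\epsilon^{-O(1)}}{T}.\]

Cover $[1,Y]^n$ by disjoint cubes of modulus $1$ whose side is a large constant times $1/\epsilon$. In one of them the popular points have density $\gg\epsilon$. By the Schwartz--Zippel bound, no non-zero polynomial of degree at most $n+1$ vanishes at all these points. Choose a subset of them on which evaluation of such polynomials is bijective. In the monomial basis, the determinant of the evaluation matrix is invariant under translation of the points, so it is at most $\epsilon^{-O(1)}$. The cofactors are at most $Y^{O(1)}$.

Cramer's rule now gives $q\leq\epsilon^{-O(1)}$ with the following property. As polynomials in $\delta$, the forms $q\,\xi_1\cdot\delta$ and $qN(\delta)\,\xi_2\cdot\delta$ have coefficients within $Y^{O(1)}/T$ and $Y^{O(1)}/(TB)$ of integers, respectively. The norm form is primitive. So the coefficients of a linear form are fixed integral combinations of the coefficients of its product with $N$. Therefore
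\[\xi=\frac{\mathbf a}{q}+(\zeta_1,\zeta_2),\qquad|\zeta_1|\leq\frac{Y^{O(1)}}T,\quad|\zeta_2|\leq\frac{Y^{O(1)}}{TB},\]
and we may assume that $\gcd(\mathbf a,q)=1$.

If $C_1$ is large, then $q\leq Y$ and the multiplier of $M_q$ at $\xi$ is close to $1$. Also $\|\xi\cdot\bd\|\geq1/(2q)$ unless $q\mid\mathbf a\cdot\bd$. The content of $\mathbf a\cdot\bd$, as a polynomial in $(\delta,b)$, is prime to $q$. Since $Y,B\geq q$, we get $\Omega(\xi)\leq O(\rho(q))+(q/T)^2$. The last term is at most $\epsilon\leq\Omega(\xi)/2$.
\end{proof}

\section{Smooth values of norm forms}\label{s4}
This section is unconditional. We construct a well distributed weight on elements of smooth norm, and use it to verify (S) in the cubic case.

\subsection{A weight}
\begin{lemma}\label{weight}
For $0<\eta<1$ there is $\kappa>0$ such that, for all large $X$, there are $W:\cO\to[0,\infty)$ and a number $\omega\asymp1$ with the following properties.
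\begin{enumerate}
\item If $|\nu|\leq X^{1+\kappa}$, then $W(\nu)\ll1$, and $W(\nu)=0$ unless $N\nu$ is $X^\eta$-smooth.
\item On any cube of side at least $X^{1-\kappa}$ and modulus at most $X^\kappa$, the mean of $W$ is $\omega+O(X^{-\kappa})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\epsilon=\eta/(10n)$, $s=\lceil n/\eta\rceil$ and $Z=X^{n(1-\epsilon)/s}$. Let $\mathcal E$ be the set of products of $s$ distinct prime ideals with norms in $(Z^{1-\epsilon},Z]$. By the prime ideal theorem, $\omega:=\sum_{\mathfrak e\in\mathcal E}1/N\mathfrak e\asymp1$. Let $W(\nu)$ count the $\mathfrak e\in\mathcal E$ dividing $\nu$, with $W(0):=0$.

Take $\kappa\leq\epsilon/2$ so small that integers up to $X^\kappa$ are prime to every $\mathfrak e$. In (1), a non-zero $\nu$ has boundedly many prime factors of norm above $Z^{1-\epsilon}$, and $|N\nu|/N\mathfrak e\ll X^{3n\epsilon}$. This proves (1).

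The lattice $\mathfrak e$ has a basis of vectors of size $\ll(N\mathfrak e)^{1/n}\leq X^{1-\epsilon}$. So its multiples have density $(1+O(X^{-\kappa}))/N\mathfrak e$ in any cube as in (2). Changing the value at $0$ costs $O(X^{n(\kappa-\epsilon)})$.
\end{proof}

\subsection{Cyclic cubic fields}
We factor the values of the cubic form in the range used by Heath-Brown for his bilinear sums in \cite{HB2}.

\begin{proof}[Proof of Theorem \ref{cubic}]
Let $G=\langle\sigma\rangle$, so that $D(\alpha)=\pm N(\alpha-\alpha^\sigma)^2$. Let $\cO_0$ be the lattice of elements of trace zero. Then $3\cO_0\subset(1-\sigma)\cO\subset\cO_0$. The map $1-\sigma$ sends the given cube, $L$-to-one, onto an $L\times L$ grid $\Pi$ in a coset of $q(1-\sigma)\cO$. Its points have size at most $L^{1+o(1)}$. We must show that $\gg L^2$ of them have $L^\eta$-smooth norm.

Take $W,\omega,\kappa$ from Lemma \ref{weight} with $X=L^{1/3}$, and put $\epsilon=\kappa/100$. Let $s=\lceil2/\eta\rceil$ and $Z^s=L^{2-\epsilon}$. Consider the products of $s$ principal primes of degree one with distinct norms in $(Z^{1-\epsilon},Z]$. For each product choose one generator $d$ whose conjugates have comparable size. Then $L^{2-3\epsilon}\leq|Nd|\leq L^{2-\epsilon}$ and $\sum_d1/|Nd|\asymp1$.

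The lattice $\cO_0\cap d\cO$ has index $|Nd|$ in $\cO_0$. So $\{y\in\cO:\op{Tr}(dy)=0\}$ has a reduced basis $y_1,y_2$ with $|y_1|\leq|y_2|$ and $|y_1||y_2|\asymp|d|$. This basis determines $d$.

Discard those $d$ with $|y_1|<|d|^{1/2}L^{-\epsilon/100}$. A primitive $y_1$ of size at most $Q$ satisfies $\op{Tr}(dy_1)=0$ for $O(Q^2/|y_1|)$ elements $d$ of size $\asymp Q$. So only $O(Q^3L^{-\epsilon/50})$ such $d$ are discarded, and $\sum1/|Nd|$ changes by $o(1)$.

For each remaining $d$ we have $|dy_i|\ll L^{1-0.49\epsilon}$. Hence $\Pi\cap d\cO$ has $(1+o(1))L^2/|Nd|$ points. Put $H=\lceil L^{\epsilon/4}\rceil$. Translation by $3qj\,dy_1$, with $0\leq j<H$, changes this set by a proportion $o(1)$. With $g=W-\omega$, it follows that
\begin{equation}\label{count}
\sum_d\sum_{dy\in\Pi}W(y)=(\omega+o(1))\sum_d\frac{L^2}{|Nd|}+O\Big(\sum_d\sum_{dy\in\Pi}\big|\E_{j<H}\,g(y+3qjy_1)\big|\Big).
\end{equation}

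Consider the terms of the error with $|d|\asymp Q$, and write $y=a_1y_1+a_2y_2$. Then
\[|y_i|\ll U:=Q^{1/2}L^{\epsilon/100},\qquad|a_i|\leq V:=L^{1+\epsilon/100+o(1)}Q^{-3/2},\]
and $L^{\epsilon/2}\leq V\leq L^{2\epsilon}$. Extend the sum to all $y_1,y_2,a_1,a_2$ in these ranges. There are $\ll U^6V^2=L^{2+0.08\epsilon+o(1)}$ terms, and every argument of $g$ has size at most $X^{1+\kappa}$. The terms with $a_2=0$ form a proportion $O(1/V)$.

For $a_2\neq0$, apply the Cauchy--Schwarz inequality in $(y_1,y_2)$. The pairs $j=j'$ contribute $O(1/H)$ to the mean square. For $j\neq j'$ we must bound
\[\E_{y_1,y_2}\,g\big((a_1+3qj)y_1+a_2y_2\big)\,g\big((a_1+3qj')y_1+a_2y_2\big).\]
Translate $(y_1,y_2)$ by $(a_2u,-(a_1+3qj)u)$ and average over $u\in[0,X^{1-\kappa}]^3$. The boundary error is $O(X^{-\kappa/2})$. The first argument stays fixed. The second runs over a cube of modulus $3q|(j'-j)a_2|\leq X^\kappa$. By Lemma \ref{weight}, the average is $O(X^{-\kappa/2})=O(1/H)$.

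Summing over dyadic $Q$, the error in \eqref{count} is at most $L^{2+0.08\epsilon+o(1)}H^{-1/2}=o(L^2)$. So the left side of \eqref{count} is $\gg L^2$. Each point of $\Pi$ contributes $O(1)$ to it, and only points of $L^\eta$-smooth norm contribute.
\end{proof}

\section{Main results}\label{s5}
In this section $K$ satisfies (S). We first estimate linear and bilinear sums of $\Phi$, and then apply a sieve. Put $\Lambda:=(\log\log X)^{C_0+2}$, with $C_0$ as in \eqref{rho}.

\begin{theorem}\label{aux}
There is $\epsilon_0=\epsilon_0(K)>0$ such that the following hold for all fixed $A,C\geq1$ and all large integers $X$.
\begin{enumerate}
\item Let $\lambda\in\cO$ with $0<|N\lambda|<X^{\epsilon_0}$, and let $\cP_0\subset[-X,X]^n$ be a cube of side at least $X(\log X)^{-A}$. Then
\[\big|\E_{\mu_1\in\cP_0}\Phi(\lambda\mu_1)\big|\leq(\log X)^{-A}.\]
\item Let $Xe^{\Lambda^5}\leq X_2\leq X^C$ and $\cP_0=[-X,X]^n\times[-X_2,X_2]^n$. Then for all functions $g_1,g_2$ bounded by $1$,
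\[\big|\E_{(\mu_1,\mu_2)\in\cP_0}\,g_1(\mu_1)g_2(\mu_2)\Phi(\mu_1\mu_2)\big|\leq(\log X)^{-A}.\]
\end{enumerate}
\end{theorem}

We prove both parts together. Let $k\in\{1,2\}$ be the number of the part, let $F$ be the function being averaged, and put $X_1=X$. If $k=1$, ignore everything that concerns the second variable. If $k=2$, put $\lambda=1$. Write $F_\cP$ for the mean of $F$ on $\cP$, and suppose that $|F_{\cP_0}|>(\log X)^{-A}$.

Among the products of cubes $\cP=\cP_1\times\cP_2\subset\cP_0$, with moduli $q_i$ and sides $L_i$, choose one that maximizes
\begin{equation}\label{max}
|F_\cP|\,L_1^{1/\Lambda}L_2^{1/\Lambda^3}.
\end{equation}
Comparison with $\cP_0$ gives
\[|F_\cP|>(\log X)^{-A},\qquad X_1/L_1\leq e^{\Lambda^2},\qquad X_2/L_2\leq e^{\Lambda^4},\qquad q_iL_i\ll X_i.\]
Put
\[Y=\lceil(\log X)^{3AC_1}\rceil,\qquad T=\lfloor L_1/Y\rfloor,\qquad B=\lfloor L_2/(XY^{n+2})\rfloor.\]
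Then $T,B\geq Y^{2C_1}$. With $\delta,b$ as in Section \ref{s3}, we use the random direction
\[\bd=(\gamma_1,\gamma_2):=\big(q_1\delta,\ q_1q_2\,bN(\delta)\delta\big).\]
It satisfies $\gamma_i\in q_i\cO$ and $T|\gamma_i|\ll q_iL_i$.

\begin{lemma}\label{bias}
For any sets $\cG_\bd\subset\cO^k$ with $\cG_\bd+\bd=\cG_\bd$,
\[\E_\bd\Big|\sum_{z\in\cG_\bd\cap\cP}(F(z)-F_\cP)\Big|=o\big(|F_\cP|\,|\cP|\big).\]
\end{lemma}

\begin{proof}
Let $g=(F-F_\cP)1_\cP$. The inner sum equals $\sum_{\cG_\bd}A_\bd g$, and $A_\bd g$ is supported on $O(|\cP|)$ points. So it suffices to show that $\E\|A_\bd g\|_2^2=o(|F_\cP|^2|\cP|)$.

Apply Proposition \ref{variance} on each coset of $q_1\cO\times q_1q_2\cO$. Then $M_qg(z)$ is the mean of $g$ on a product $\cP'$ of cubes with moduli $qq_1,qq_1q_2$ and sides $T',T'B$. Only $O(|\cP|/Y)$ points $z$ give a $\cP'$ that meets $\cP$ without lying in it.

We have $L_1/T'\leq Y^{O(1)}$ and $L_2/(T'B)\leq e^{2\Lambda^2}$. So if $\cP'\subset\cP$, the maximality of \eqref{max} gives
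\[|F_{\cP'}|\leq\big(1+O(\Lambda^{-1}\log Y)\big)|F_\cP|.\]
Sum the identity
\[|F_{\cP'}-F_\cP|^2=|F_{\cP'}|^2-|F_\cP|^2-2\op{Re}\overline{F_\cP}(F_{\cP'}-F_\cP)\]
over these $z$, and use $\sum_zM_qg(z)=0$. We obtain
\[\|M_qg\|_2^2\ll|\cP|\big(|F_\cP|^2\Lambda^{-1}\log Y+Y^{-1}\big).\]
The lemma follows from \eqref{rho}, since $(\log Y)^{C_0+1}=o(\Lambda)$ and $Y^{-1/C_1}\leq(\log X)^{-3A}$.
\end{proof}

We now choose $\cG_\bd$. Put $\eta=1/(400n)$, and let $\eta'>0$ be a smaller constant, fixed below. To $z=(\mu_1,\mu_2)$ attach $\alpha_z(t)=\lambda\prod_i(\mu_i+t\gamma_i)$. Form the determinants \eqref{det} with $\beta_i=\mu_i$, leaving out $\lambda$. They are linear forms in $z$, invariant under $z\mapsto z+\bd$. The factor $\lambda$ multiplies $\Delta$ by $(N\lambda)^{2n-2}$ and does not change $r(t)$. We single out the determinant
\[\ell_0(z):=\mu_k\gamma_1^{\sigma_0}-\mu_1^{\sigma_0}\gamma_k.\]

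Call $\bd$ \emph{admissible} if $k=1$, or if $b\geq B/Y$ and every prime power dividing $b$ is less than $X^{\eta'}$. If $\bd$ is not admissible, put $\cG_\bd=\emptyset$. Otherwise, let $\cG_\bd$ consist of the $z$ such that:
\begin{itemize}
\item[(a)] every prime power dividing $\Delta$ is at most $X^{1/100}$;
\item[(b)] each determinant with indices $i,j$ has absolute value at least $X_iX_jX^{-1-\eta}$;
\item[(c)] some prime $q\geq X^{\eta'}$ divides $N\ell_0(z)$ and has $q^3\nmid\Delta$.
\end{itemize}

If $z\in\cG_\bd\cap\cP$ and $|N\lambda|<X^{\eta'}$, then $\alpha_z$ is good. Only condition (2) of Definition \ref{good} needs comment. Substitute $t=Xt'$ and divide the $i$-th linear factor by $X_i$. This does not change the values of $r$. All coefficients become at most $X^{o(1)}$, and all determinants at least $X^{-\eta}$. So \eqref{r} gives $|r(t)|\leq X^{4n\eta+o(1)}$ for $|t|\leq X$.

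\begin{lemma}\label{plenty}
If $\eta'$ is small enough in terms of $K$ and $C$, and $|N\lambda|<X^{\eta'}$, then $\E_\bd|\cG_\bd\cap\cP|\gg|\cP|$. For $k=1$, the constant $\eta'$ depends only on $K$.
\end{lemma}

\begin{proof}
We first make $\Delta$ smooth. The constants in this part of the proof do not depend on $\eta'$ or $A$. Put $\delta^\#=N(\delta)/\delta$ and
\[\cV_\delta:=\{\mu\in\cO:D(\mu\delta^\#)\text{ is }X^\eta\text{-smooth}\}.\]
This set is invariant under translation by $\delta$. The integer $\prod_{\sigma\neq\tau}(\mu^\sigma\delta^\tau-\mu^\tau\delta^\sigma)$ divides $D(\mu\delta^\#)$. So if $\mu_i\in\cV_\delta$ and $\bd$ is admissible, the determinants with indices $i,i$ have $X^\eta$-smooth norm.

Translation by $\pm q_i\delta u$, with $u\in[0,L_i/Y^2)^n$, changes $\cP_i$ by a proportion $o(1)$. Choose the sign to be that of $N\delta$. As $u$ varies, $(\mu\pm q_i\delta u)\delta^\#$ runs over a cube of modulus $q_i|N\delta|$, to which (S) applies. Therefore
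\[|\cV_\delta\cap\cP_i|\gg|\cP_i|\qquad\text{for every }\delta.\]
This makes $\Delta$ smooth on a positive proportion of $\cP$ when $k=1$.

Let $k=2$, and let $E_\delta$ be the set of $\mu\in\cV_\delta\cap\cP_2$ with $X^\eta$-smooth norm. Take $W,\omega$ from Lemma \ref{weight}, at scale $X_2$ and with exponent $\eta/C$. Apply the case $k=1$ of Proposition \ref{variance} to $g=(W-\omega)1_{\cP_2}$, with direction $q_2\delta$ and length $\lfloor L_2/Y\rfloor$. Lemma \ref{weight} gives $\|M_qg\|_2^2\ll|\cP_2|/Y$. As in Lemma \ref{bias}, we get $\E_\delta|\sum_{\cV_\delta}g|=o(|\cP_2|)$. Hence $|E_\delta|\gg|\cP_2|$ for at least half of the $\delta$. Fix such a $\delta$.

Up to sign and conjugation, the remaining determinants are
\[\mu_2\gamma_1^\sigma-\mu_1^\sigma\gamma_2=q_1\delta^\sigma(\mu_2+bv_\sigma),\qquad v_\sigma:=-q_2\delta(\delta^\#\mu_1)^\sigma,\quad\sigma\neq1.\]
Here $v_\sigma\in q_2\cO$ and $B|v_\sigma|\ll q_2L_2/Y^2$.

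We use the theorem of Furstenberg and Katznelson \cite{FK} in the following form. For $c>0$ there is $a_0$ such that every subset of $\{0,\dots,a_0\}^{n-1}$ of density at least $c$ contains points $y,\,y+ae_1,\dots,y+ae_{n-1}$ with $a\geq1$, where the $e_i$ are the standard basis vectors. Take $c$ to be a small constant, and fix $\mu_1\in\cV_\delta\cap\cP_1$ and $b_0\in[B/2a_0,B/a_0]$. For $\mu\in\cP_2$, consider
\[\Big\{y\in\{0,\dots,a_0\}^{G\setminus\{1\}}:\ \mu+b_0\sum_\sigma y_\sigma v_\sigma\in E_\delta\Big\}.\]
The mean density of this set is $|E_\delta|/|\cP_2|-o(1)$. So it has density at least $c$ for $\gg|\cP_2|$ values of $\mu$. Consequently there are $\gg|\cP_2|$ pairs $(\mu_2,a)$ with $1\leq a\leq a_0$ such that $\mu_2$ and all the $\mu_2+ab_0v_\sigma$ lie in $E_\delta$.

Now sum over $\mu_1$ and take the most frequent $a$. If $b=ab_0$ gives an admissible direction, then $\Delta$ is $X^\eta$-smooth on at least $c_1|\cP|$ points of $\cP$, where $c_1>0$ is constant. For any fixed $\eta'$, a positive proportion of the $b_0$ have all their prime power divisors below $X^{\eta'}/a_0$, by Dickman's theorem. Each $b$ arises from at most $a_0$ values of $b_0$.

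For either $k$, it remains to show the following for admissible $\bd$. If $\eta'$ is small, then at most $c_1|\cP|/2$ points of $\cP$ have $X^\eta$-smooth $\Delta$ but fail (a), (b) or (c).

Let $\q$ lie over a prime $q\in[X^{\eta'},X^\eta]$. Modulo $\q$, the $\mu_i^\sigma$ are independent linear forms and the $\gamma_i^\sigma$ are units. So the determinants are non-zero and pairwise non-proportional modulo $\q$. Hence $q^3\mid\Delta$ on a proportion $O(q^{-2})$ of $\cP$, and the sum of these proportions is $o(1)$.

If $q$ splits completely, the event $q\mid N\ell_0$ has density between $1/q$ and $n/q$. These events are pairwise independent on $\cP$, up to negligible errors. By Chebyshev's inequality, (c) fails on a proportion $O(1/\log(\eta/\eta'))+o(1)$.

As a polynomial in the coordinates of $\cP$, the content of $\Delta$ divides a bounded power of $q_1q_2b\,N(\delta\lambda)\op{disc}K$. Its prime power divisors are therefore at most $X^{O(\eta')}$. For $p<X^{\eta'}$ choose $p^j\in[X^\eta,X^{2\eta}]$. By \eqref{zeros}, $p^j$ divides the primitive part of $\Delta$ on a proportion $O(X^{-c_2})$, where $c_2=c_2(n)>0$. If $\eta'$ is small, the sum over $p$ is $o(1)$. Together with the bound for $q^3\mid\Delta$, this gives (a) at all but $o(|\cP|)$ points where $\Delta$ is smooth.

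Finally, a determinant with indices $i\leq j$ is an affine function of $\mu_j$ with a coefficient of size at least $X_iX^{-1-o(1)}$. Since $L_j\geq X_jX^{-o(1)}$, condition (b) fails on a proportion $o(1)$.
\end{proof}

\begin{lemma}\label{cancel}
If $|N\lambda|<X^{\eta'}$, then for every $\bd$,
\[\sum_{z\in\cG_\bd\cap\cP}F(z)\ll|\cP|(\log X)^{-2A}.\]
\end{lemma}

\begin{proof}
Translation by $t\bd$, with $0\leq t<X^{1/2}$, preserves $\cG_\bd$ and changes $\cP$ by a proportion $X^{-1/2+o(1)}$. For $k=1$, average over $t$ and apply Proposition \ref{line}.

For $k=2$, put $\Psi(\mu_1,\mu_2)=1_{\cG_\bd}(\mu_1,\mu_2)\Phi(\mu_1\mu_2)$. Two applications of the Cauchy--Schwarz inequality give
\[\big|\E_\cP\,g_1g_2\Psi\big|^4\leq\E_{\mu_i,\mu_i'\in\cP_i}\Psi(\mu_1,\mu_2)\overline{\Psi(\mu_1',\mu_2)}\,\overline{\Psi(\mu_1,\mu_2')}\Psi(\mu_1',\mu_2').\]
Replace $\mu_i,\mu_i'$ by $\mu_i+t\gamma_i,\mu_i'+t\gamma_i$ and average over $t$.

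Fix $(\mu_1,\mu_2)\in\cG_\bd\cap\cP$, and take $q$ from (c). Since $q^3\nmid\Delta$, the prime $q$ divides the norm of no determinant that involves only $\mu_1$ or only $\mu_2$. Every other determinant of the other three pairs is a non-constant affine function of $(\mu_1',\mu_2')$ modulo each $\q\mid q$. So, outside a proportion $O(1/q)$ of the $(\mu_1',\mu_2')$, the prime $q$ divides none of the other three values of $\Delta$. For each remaining quadruple, either the product vanishes for all $t$ or Proposition \ref{line} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aux}]
Let $\epsilon_0$ be the constant $\eta'$ of Lemma \ref{plenty} for $k=1$. The three lemmas give
\[|F_\cP|\,|\cP|\ll|F_\cP|\,\E_\bd|\cG_\bd\cap\cP|\leq o\big(|F_\cP|\,|\cP|\big)+O\big(|\cP|(\log X)^{-2A}\big).\]
For large $X$, this contradicts $|F_\cP|>(\log X)^{-A}$.
\end{proof}

The final step is a standard sieve decomposition; compare \cite{Ha}.

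\begin{proof}[Proof of Theorem \ref{main}]
Put $z=x^{\epsilon}$ with $\epsilon=\min(1/10,\epsilon_0/4n)$. Put $V=\exp((\log\log x)^{C_K})$ with $C_K=5C_0+11$. We first translate Theorem \ref{aux} to ideals.

Multiply each ideal prime to $S$ by a class representative so as to make it principal. Choose its generator in the usual fundamental domain for the units, and separate the cases according to the class and the sign of the norm. Then \eqref{ideal} applies, with one of finitely many values of $c$. The generators for the ideals of norm at most $y$ lie in fixed residue classes. Within those classes they fill out the dilate by $y^{1/n}$ of a fixed bounded region with Lipschitz boundary. Tiling this region by cubes, part (1) gives, for every $A$,
\begin{equation}\label{I}
\sum_{N\n\leq x/N\fd}\varphi(\fd\n)\ll\frac{x}{N\fd\,(\log x)^A}\qquad(N\fd\leq z).
\end{equation}
Part (2) gives
\begin{equation}\label{II}
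\sum_{N\m\asymp M_1}\ \sum_{N\n\asymp M_2}g_1(\m)g_2(\n)\varphi(\m\n)\ll\frac{x}{(\log x)^A}
\end{equation}
for $|g_i|\leq1$, provided that $M_1\gg z$, $M_2\gg VM_1$ and $M_1M_2\ll x$.

We may insert in \eqref{II} boundedly many conditions $u(\m)\leq v(\n)$, where $u,v$ take integer values of size $x^{O(1)}$. Fourier expansion removes each at the cost of a factor $O(\log x)$. We may also allow $|g_2(\n)|\leq\tau(\n)$, the number of ideal divisors. Indeed, the terms with $\tau(\n)>(\log x)^{A'}$ contribute $O(x(\log x)^{3-A'})$.

Order the prime ideals by norm, breaking ties arbitrarily. Let $\Sigma$ be the sum of $\varphi(\n)$ over the ideals of norm at most $x$ that have no prime factor of norm at most $z$. Then
\[\Sigma=\sum_\fd\mu_K(\fd)\sum_{N\n\leq x/N\fd}\varphi(\fd\n),\]
where $\mu_K$ is the M\"obius function and $\fd$ is composed of primes of norm at most $z$. For $N\fd\leq z$, use \eqref{I}.

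Otherwise write $\fd=\m\fd'$, where $\m$ is the shortest initial segment of the ordered factorization of $\fd$ with $N\m>z$. Then $N\m\leq z^2$. Only two conditions link $\m$ to $\fd'$ and $\n$: the bound on the total norm, and the requirement that the last prime of $\m$ precede every prime of $\fd'$. Remove both by Fourier expansion and treat $\fd'\n$ as one variable, with coefficient bounded by $\tau$. The range $N(\fd'\n)\leq x^{1/2}$ is trivially negligible, and \eqref{II} covers the rest. Thus $\Sigma\ll x(\log x)^{-A}$.

On the other hand, extracting the first prime factor gives
\[\Sigma=1+\sum_{z<N\p\leq x}\varphi(\p)+\sum_{z<N\p\leq\sqrt x}\ \sum_\n\varphi(\p\n).\]
Here $\n\neq(1)$, $N(\p\n)\leq x$, and no prime factor of $\n$ precedes $\p$. The terms of the double sum with $N(\p\n)\leq x/V$ contribute $O(x/V)$. Among the others, those with $N\p\leq\sqrt x/V$ are covered by \eqref{II}. If $N\p>\sqrt x/V$, then $\n$ is prime, and the number of such terms is
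\[\ll\frac{x}{\log x}\sum_{\sqrt x/V<N\p\leq\sqrt x}\frac1{N\p}\ll\frac{x\log V}{(\log x)^2}.\]
Outside $S$, we have $\varphi(\p)=e(\theta_\p/p)$ if $\p$ has prime norm $p$, and $\varphi(\p)=0$ otherwise. The theorem follows.
\end{proof}

\end{document}
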